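# Fourier coefficients of logarithmic vector-valued modular forms: beyond the Rankin–Selberg exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knopp and Mason proved that the coefficients of a logarithmic vector-valued cusp form of weight $k$ are $O(n^{(k+\alpha)/2})$, where $\alpha$ bounds the growth of the representation. We replace $\alpha$ by the exact mean-square exponent $\beta\le\alpha$, and we save a further power $n^{37/184-\varepsilon}$. Since $37/184=1/5+1/920$, the result is new even for unitary representations. In particular it improves Selberg's bound $O(n^{k/2-1/5})$ for cusp forms on noncongruence subgroups. Non-cuspidal forms are also treated.

## 1. Introduction

### Setting

Let $\Gamma=\mathrm{SL}_2(\mathbb Z)$, with its usual generators $S,T$, and put $e(x)=\exp(2\pi ix)$. Let $V$ be a finite-dimensional Hilbert space and let $k\in\mathbb R$. Let $\rho:\Gamma\to \mathrm{GL}(V)$ be a map for which $(c\tau+d)^k\rho(\gamma)$ is an automorphy factor, using the principal branch. Thus $\rho$ is multiplicative up to scalars of modulus one, and for $k\in\mathbb Z$ it is simply a representation. As in [KM3], we assume that the eigenvalues of $\rho(T)$ have modulus one. Write $\rho(T)=e(E)$, where $E$ has eigenvalues $\mu\in[0,1)$, spectral projections $\Pi_\mu$ and nilpotent part $N$.

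A *holomorphic logarithmic vector-valued modular form* is a holomorphic map $F$ from the upper half-plane to $V$ such that
$$F(\gamma\tau)=(c\tau+d)^k\rho(\gamma)F(\tau),\qquad F(\tau)=e(\tau E)\sum_{n\ge0}A(n)e(n\tau).$$
The Fourier coefficients in the sense of [KM3] are fixed linear functionals of the vectors $A(n)$. The constant term $F_0(\tau)=e(\tau N)\Pi_0A(0)$ is a polynomial in $\tau$. The form is *cuspidal* if $F_0=0$.

### Previous results

There is an $\alpha\ge0$ with $\|\rho(\gamma)\|\ll\|\gamma\|^\alpha$. This follows from the Euclidean algorithm and submultiplicativity of the norm [KM3, §3]. With such an $\alpha$, Knopp and Mason [KM1, KM3] proved for integral $k$ that
$$A(n)\ll n^{k+\alpha},\qquad\text{and}\qquad A(n)\ll n^{(k+\alpha)/2}\ \text{ for cusp forms.}\tag{1.1}$$
Bajpai, Bhakta and Finder [BBF] extended bounds of this shape to Fuchsian groups. For non-logarithmic forms of sufficiently large weight, [KM2] gives $O(n^{k-1})$.

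For unitary $\rho$, Selberg [S] extended the method of Rankin [Ran] and obtained $A(n)\ll n^{k/2-1/5}$ for cusp forms. This covers every subgroup of finite index in $\Gamma$. To my knowledge it has remained the best bound for noncongruence subgroups, and it is the bound used in [LL] and [Rac].

Stronger results need arithmetic structure. Examples are Deligne's bound and the improvements in the Rankin–Selberg problem for Hecke eigenforms [Hu, DLY].

### New results

Define
$$\beta=\inf\Big\{b:\ \sum_{\|\gamma\|\le R}\|\rho(\gamma)\|^2\ll R^{2+2b}\Big\}.$$
The sum has $O(R^2)$ terms, so $\beta\le\alpha$. For unitary $\rho$ we have $\beta=0$. If $F$ is cuspidal, put $\theta=0$. Otherwise put
$$D=\deg F_0,\qquad \theta=\max\big(0,\tfrac12(k+2D-1-\beta)\big).$$

**Theorem 1.** *Let $\delta=\frac{37}{184}=\frac15+\frac1{920}$ and $\varepsilon>0$. If $F$ is cuspidal, then*
$$A(n)\ll n^{(k+\beta)/2-\delta+\varepsilon}.$$
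*For every holomorphic $F$,*
$$A(n)\ll\begin{cases}n^{(k+\beta)/2-\delta(1-2\theta)+\varepsilon}&\text{if }\theta\le\frac12,\\ n^{k+D-1+\varepsilon}&\text{if }\theta\ge\frac12.\end{cases}$$

Since $D\le\alpha$, the general exponent is at most $\max\big(\frac{k+\alpha}2,\,k+\alpha-1\big)+\varepsilon$, compared with $k+\alpha$ in (1.1).

**Corollary 2.** *The Fourier coefficients of a cusp form of weight $k$ on any finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$ are $O(n^{k/2-1/5-1/920+\varepsilon})$.*

Indeed, the translates of the form by coset representatives make up a vector-valued cusp form with unitary $\rho$.

The next theorem shows that $\beta$ is the correct invariant of $\rho$.

**Theorem 3.** *For $X\ge1$,*
$$\sum_{n\le X}|A(n)|^2\ll X^{k+\beta+2\theta+\varepsilon}.$$
*If $F$ is cuspidal and its values span $V\neq0$, then $\sum_{n\ge1}|A(n)|^2n^{-w}$ has abscissa of convergence exactly $k+\beta$.*

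I do not claim that $\delta$ is optimal. The form $\eta^3$, of weight $3/2$, shows that it cannot exceed $1/4$ in this generality.

The main new ingredient is a large sieve inequality. We write $x\sim X$ for $X\le x<2X$.

**Theorem 4.** *Let $n\ge2$, $Q=n^{55/184}$ and $M_0=n/Q^2$. Let $1\le C\le Qn^\varepsilon$, $0<M\le M_0n^\varepsilon$ and $\mu\in\mathbb R$. For all complex $b_m$ and either sign,*
$$\sum_{c\sim C}\ \sum_{0\le d<c}\Big|\sum_{\substack{m\in\mu+\mathbb Z\\ m\sim M}}b_m\,e\Big(\frac{-md\pm2\sqrt{mn}}c\Big)\Big|^2\ll_\varepsilon n^{O(\varepsilon)}Q^2\sum_m|b_m|^2 .$$

After switching divisors, the off-diagonal part becomes a sum of unitary operators. The triangle inequality would lead to $Q=n^{3/10}$, which is Selberg's exponent. We obtain cancellation from the fact that these operators have nontrivial double commutators.

The use of commutation phases was suggested by uncertainty relations for Pauli operators [HO, GHG]. Section 2 adapts Hecke's classical argument, and Section 5 uses a variant of the delta method of [DFI].

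### Standard tools

We use integration by parts and the stationary phase expansion [Hö, Theorems 7.7.1 and 7.7.5]. We also use the following case of the double large sieve [BI, Lemma 2.4]. If $\xi_j\in\mathbb R^2$ are bounded, $J\ge1$, $J'\asymp J$ and $z_j\in\mathbb C$, then for some constant $C_0$,
$$\Big|\sum_{j,j'}z_{j'}\bar z_j\,e\big(J'\det(\xi_{j'},\xi_j)\big)\Big|\ll J\sum_{|\xi_j-\xi_{j'}|\le C_0/J}|z_jz_{j'}|.\tag{1.2}$$

## 2. Proof of Theorem 3

The homomorphism $|\det\rho|$ is trivial, because $\Gamma$ is generated by elements of finite order. Hence $\|\rho(\gamma)\|\ge1$ and $\beta\ge0$. If $N^l\ne0$, then $\|\rho(T^r)\|\gg|r|^l$. Summing the squares over $|r|\le R$ gives
$$l\le\beta+\tfrac12\qquad\text{whenever }N^l\neq0.\tag{2.1}$$

Put $\Phi(\tau)=y^{k/2}F(\tau)$, where $\tau=x+iy$. Then $|\Phi(\gamma z)|=|\rho(\gamma)\Phi(z)|$. The matrices $e(\pm\tau E)$ are bounded for bounded $\tau$, so Parseval's identity gives
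$$\int_{-2}^2|F(x+iy)|^2dx\asymp\sum_n|A(n)|^2e^{-4\pi ny}\qquad(0<y\le2).\tag{2.2}$$

**Upper bound.** Let $\mathcal B=[-2,2]\times[1/X,2/X]$ and $dv=y^{-2}dx\,dy$. By (2.2),
$$\sum_{n\le X}|A(n)|^2\ll X^{k-1}\int_{\mathcal B}|\Phi|^2dv.$$
We must show that the integral is $O(X^{1+\beta+2\theta+\varepsilon})$.

For $H=\frac12,1,2,4,\dots$, let $\mathcal F_H$ be the part of the standard fundamental domain with $\operatorname{Im}z\sim H$. Its volume is $O(1/H)$. If $z\in\mathcal F_H$ and $\gamma z\in\mathcal B$, then $|az+b|\ll|cz+d|\asymp\sqrt{XH}$. Therefore
$$\max(|a|,|c|)\ll\sqrt{X/H},\qquad \|\gamma\|\ll\sqrt{XH}.$$
We sum $\int_{\mathcal F_H}(\operatorname{Im}z)^k|\rho(\gamma)F(z)|^2dv$ over these $H$ and $\gamma$, writing $F=(F-F_0)+F_0$.

On $\mathcal F_H$ the function $F-F_0$ is exponentially small in $H$. Its total contribution is therefore $O(X^{1+\beta+\varepsilon})$.

For $F_0$, suppose that $\max(|a|,|c|)\sim C$. Write $\gamma=\gamma_0T^r$ with $\|\gamma_0\|\ll C$. Then $|r|,|z|\ll\sqrt{XH}/C$, and $\rho(T)^rF_0(z)=F_0(z+r)$. The contribution of the pair $(C,H)$ is thus
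$$\ll X^\varepsilon\, C^{2+2\beta}H^{k-1}\big(\sqrt{XH}/C\big)^{2D+1}.$$
This is a monomial on the region $C,H\gg1$, $C^2H\ll X$, so it suffices to evaluate it at $(C,H)=(1,1)$, $(\sqrt X,1)$ and $(1,X)$. Apart from $X^\varepsilon$, the values are $X^{D+1/2}$, $X^{1+\beta}$ and $X^{k+2D}$. By (2.1) and the definition of $\theta$, each is at most $X^{1+\beta+2\theta}$. Summing over dyadic $C$ and $H$ proves the upper bound.

**Lower bound.** For a nonzero cusp form, the upper bound forces $k+\beta\ge0$. For small $t>0$, the form $F/\eta^{2t}$ is cuspidal of weight $k-t$ and has the same $\beta$. Hence $k+\beta>0$.

Let $\mathcal U$ be the hyperbolic disc of radius $1/2$ about $i$. The values of $F$ on $\mathcal U$ span $V$, so $\int_{\mathcal U}|B\Phi|^2dv\gg\|B\|^2$ for all $B\in\operatorname{End}V$. If $|\gamma i|\le1$, then $\gamma\mathcal U\subset[-2,2]\times(0,2]$, and $y\asymp\|\gamma\|^{-2}$ on $\gamma\mathcal U$. For every $\gamma$, one of $\gamma$ and $S\gamma$ satisfies this condition. The discs $\gamma\mathcal U$ have bounded overlap. So for $w>0$, (2.2) gives
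$$\sum_\gamma\frac{\|\rho(\gamma)\|^2}{\|\gamma\|^{2+2(w-k)}}\ll\int_0^2\!\!\int_{-2}^2|F|^2y^{w-1}dx\,dy\ll\sum_n\frac{|A(n)|^2}{(1+n)^w}.$$
The left side diverges if $w<k+\beta$. ∎

## 3. Cancellation in a sum of oscillatory operators

In this section implied constants depend only on $\varepsilon$.

**Proposition 5.** *Let $\lambda\ge1$, $1\le J\le\lambda^{1/7}$ and $\kappa=(J/\lambda)^{1/3}$. Let $x_j=(a_j,\vartheta_j)$, $1\le j\le K$, be points of $[1,2]\times[0,1]$, no two of which lie in the same half-open square of the grid $(1,0)+J^{-1}\mathbb Z^2$. Let $|c_j|\le1$, and put*
$$\mathcal K(y,y')=\sum_jc_j\,e\Big(\frac{\lambda a_j^2}{y+y'}+\frac{\lambda\kappa\vartheta_j}2(y^2-y'^2)\Big).$$
*Then the operator on $L^2[\frac12,2]$ with kernel $\mathcal K$ has norm $O(\lambda^{-1/2}K^{1/2}J^{7/8+\varepsilon})$.*

Note that $K\ll J^2$. When $K\asymp J^2$, the proposition saves $J^{1/8-\varepsilon}$ over the triangle inequality.

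### Step 1. Weyl calculus

On $L^2(\mathbb R)$ let $P=\frac i{2\pi\lambda}\frac d{dy}$, and let $Y$ be multiplication by $\kappa y$. With $h=\kappa/(2\pi\lambda)$ we have
$$[P,Y]=ih,\qquad \kappa^4/h=2\pi J,\qquad Jh\le\kappa\le J^{-2}.$$
By a *symbol* we mean a function $\sigma(p,q)=\int e^{i(sp+tq)}d\nu(s,t)$, where each moment of $|\nu|$ is bounded independently of the parameters. Put
$$\operatorname{Op}\sigma=\int e^{i(sP+tY)}d\nu(s,t),$$
so that $\|\operatorname{Op}\sigma\|\ll1$. If $g$ is a fixed Schwartz function and $|\vartheta|\le1$, then $g(p+\vartheta q)$ is a symbol, with operator $g(P+\vartheta Y)$.

With $\omega=st'-ts'$, the Weyl relation is
$$e^{i(sP+tY)}e^{i(s'P+t'Y)}=e^{-ih\omega/2}e^{i((s+s')P+(t+t')Y)}.$$
Since $\frac2h\sin\frac{h\omega}2=\omega+O(h^2|\omega|^3)$, it gives
$$\tfrac ih[\operatorname{Op}\sigma,\operatorname{Op}\sigma']=\operatorname{Op}\big(\{\sigma,\sigma'\}+h\sigma''\big),\qquad\{\sigma,\sigma'\}=\sigma_q\sigma'_p-\sigma_p\sigma'_q,\tag{3.1}$$
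where $\sigma''$ is again a symbol. It also gives $e^{i(sP+tY)}=e^{ihst/2}e^{isP}e^{itY}$, and hence
$$\|(\operatorname{Op}\sigma-\sigma(P,0))u\|\ll\|Yu\|+h\|u\|.\tag{3.2}$$
We shall also use the identity $[Y,g(P+\vartheta Y)]=-ih\,g'(P+\vartheta Y)$.

### Step 2. Reduction to unitary operators

Let $I=[\frac1{64},16]$. Fix $\chi\in C_c^\infty((\frac1{32},8))$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac1{16},4]$. Fix a real $\varphi\in C_c^\infty(\mathbb R)$ with $\varphi(p)=2\sqrt p$ near $I$. Put
$$\phi_j(p,q)=a_j\varphi(p+\vartheta_jq),\qquad X_j=\tfrac ih\operatorname{Op}\phi_j,$$
$$U_j=\exp(\kappa X_j)=e\big(\lambda a_j\varphi(P+\vartheta_jY)\big).$$
The $X_j$ are bounded and skew-adjoint, so the $U_j$ are unitary.

The operator $P+\vartheta Y$ is the conjugate of $P$ by multiplication by $e(\lambda\kappa\vartheta y^2/2)$. So the kernel of $U_j\chi(P+\vartheta_jY)$ at $(y,-y')$ is $e(\lambda\kappa\vartheta_j(y^2-y'^2)/2)$ times
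$$\lambda\int\chi(p)\,e\big(\lambda(2a_j\sqrt p-pu)\big)dp=e(-\tfrac18)\sqrt{2\lambda}\,a_ju^{-3/2}e(\lambda a_j^2/u)+O(\lambda^{-1/2}).$$
Here $u=y+y'\in[1,4]$, and we used stationary phase at $p=a_j^2/u^2$.

Multiplying a kernel on $[\frac12,2]^2$ by the smooth function $(y+y')^{3/2}$ increases its norm by at most a bounded factor, as one sees by Fourier expansion. On unit vectors supported in $[-2,2]$, (3.2) lets us replace $\chi(P+\vartheta_jY)$ by $\chi(P)$ with error $O(\kappa)$. The errors total $O(K\kappa+K\lambda^{-1/2})=O(1)$. After renaming $c_j/a_j$ as $c_j$, it therefore suffices to prove
$$\|\mathcal Sf\|^8\ll K^4J^{7+\varepsilon},\qquad \mathcal S=\sum_jc_jU_j,\quad f=\chi(P)f_0,\tag{3.3}$$
for every unit vector $f_0$ supported in $[-2,2]$.

Any vector $u$ obtained from $f$ by applying a bounded number of the $U_j^{\pm1}$ satisfies
$$\|u\|\le1,\qquad\|Yu\|\ll\kappa,\qquad\|u-1_I(P)u\|\ll\kappa.\tag{3.4}$$
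The second bound holds because $\|Yf\|\ll\kappa$ and $\|[Y,U_j^{\pm1}]\|\ll h\lambda\ll\kappa$. For the third, fix a smooth $\chi_1$ supported in $I$ and equal to $1$ on the support of $\chi$. Then $\chi_1(P)f=f$, and (3.1) gives
$$\|[\chi_1(P),U_j^{\pm1}]\|\le\kappa\|[\chi_1(P),X_j]\|\ll\kappa.$$

### Step 3. Producing commutators

We have $\|\mathcal Sf\|^2=\sum_jc_j\langle \mathcal S^*U_jf,f\rangle$. By Cauchy–Schwarz,
$$\|\mathcal Sf\|^4\le K\sum_j\|\mathcal S^*U_jf\|^2=K\sum_{l,l'}c_l\bar c_{l'}\sum_j\langle U_j^{-1}U_lU_{l'}^{-1}U_jf,f\rangle .$$
For given $l,l'$, put $L=U_lU_{l'}^{-1}$ and $V_j=L^{-1}U_j^{-1}LU_j$. The inner sum has modulus at most $\|\sum_jV_jf\|$. A second application of Cauchy–Schwarz gives
$$\|\mathcal Sf\|^8\le K^4\sum_{l,l'}\Big\|\sum_jV_jf\Big\|^2.\tag{3.5}$$
Put $u_j=V_j^{-1}f$ and $\Omega_{jj'}=V_j^{-1}V_{j'}^{-1}V_jV_{j'}$. By unitarity,
$$\langle V_jf,V_{j'}f\rangle=\langle\Omega_{jj'}u_{j'},u_j\rangle.\tag{3.6}$$

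### Step 4. Evaluating the double commutator

Let $\Omega(t)$ be the word $\Omega_{jj'}$ with each $U_r$ replaced by $\exp(tX_r)$. The corresponding word $V_j(t)$ has power series $1+t^2[X_l-X_{l'},X_j]+\cdots$. Hence
$$\Omega(t)=1+t^4Z+\cdots,\qquad Z=\big[[X_l-X_{l'},X_j],[X_l-X_{l'},X_{j'}]\big].\tag{3.7}$$

We need a version of this that is uniform in $h$. Write $\Omega(t)=e^{tZ_1}\cdots e^{tZ_r}$, where $r$ is bounded and each $Z_\nu$ is one of the $\pm X$'s. Then
$$\Omega'(t)\Omega(t)^{-1}=\sum_\nu\operatorname{Ad}(e^{tZ_1})\cdots\operatorname{Ad}(e^{tZ_{\nu-1}})Z_\nu .$$
By (3.1), every iterated bracket of boundedly many $X$'s has norm $O(1/h)$. For such a bracket $B$, Taylor's formula gives
$$\operatorname{Ad}(e^{tZ_\nu})B=\sum_{m=0}^3\frac{t^m}{m!}(\operatorname{ad}Z_\nu)^mB+O(t^4/h).$$
Apply this repeatedly, starting with the innermost $\operatorname{Ad}$. The outer ones are isometries, so they do not enlarge the remainders. For $0\le t\le1$, it follows that $\Omega'\Omega^{-1}$ is a cubic polynomial in $t$ plus $O(t^4/h)$. By (3.7) that polynomial is $4t^3Z$.

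Since $Z$ is skew-adjoint, the derivative of $e^{-t^4Z}\Omega(t)$ has norm $O(t^4/h)$. Integrating up to $t=\kappa$ gives
$$\Omega_{jj'}=\exp(\kappa^4Z)+O(J\kappa).$$

By (3.1), $\kappa^4Z=2\pi iJ\operatorname{Op}\zeta+O(Jh)$, where $\zeta$ is the real symbol
$$\zeta=\big\{\{\phi_l-\phi_{l'},\phi_j\},\{\phi_l-\phi_{l'},\phi_{j'}\}\big\}.$$
Put $B_0=2\pi iJ\zeta(P,0)$. For $0\le s\le1$, (3.4) gives $\|Ye^{sB_0}u_{j'}\|\ll\kappa+Jh\ll\kappa$. Duhamel's formula and (3.2) then give
$$\|(e^{\kappa^4Z}-e^{B_0})u_{j'}\|\le\sup_{0\le s\le1}\|(\kappa^4Z-B_0)e^{sB_0}u_{j'}\|\ll J\kappa.$$
As $J\kappa\le1/J$, we conclude that
$$\Omega_{jj'}u_{j'}=e\big(J\zeta(P,0)\big)u_{j'}+O(1/J).\tag{3.8}$$

It remains to compute $\zeta(p,0)$ for $p\in I$. Near $I\times\{0\}$,
$$\{\phi_l,\phi_j\}=\frac{a_la_j(\vartheta_l-\vartheta_j)}{\sqrt{(p+\vartheta_lq)(p+\vartheta_jq)}}.$$
Put $w_\nu=a_l\vartheta_l^\nu-a_{l'}\vartheta_{l'}^\nu$ for $\nu=0,1,2$, and define
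$$\xi(a,\vartheta)=a\,(w_1-w_0\vartheta,\ w_2-w_0\vartheta^2),\qquad\xi_j=\xi(x_j).$$
The gradient of $\{\phi_l-\phi_{l'},\phi_j\}$ at $(p,0)$ is $-p^{-2}(\xi_j^{(1)},\frac12\xi_j^{(2)})$. Therefore
$$\zeta(p,0)=\tfrac12p^{-4}\det(\xi_{j'},\xi_j)\qquad(p\in I).$$

Let $u\mapsto\hat u$ be the unitary Fourier transform that turns $P$ into multiplication by $p$. By (3.4), (3.6) and (3.8),
$$\Big\|\sum_jV_jf\Big\|^2=\int_I\sum_{j,j'}e\Big(\frac J{2p^4}\det(\xi_{j'},\xi_j)\Big)\hat u_{j'}(p)\overline{\hat u_j(p)}\,dp+O(K^2/J).$$
Apply (1.2) for each $p$, and use $\int|\hat u_j\hat u_{j'}|\le1$. Since $K\ll J^2$, (3.5) becomes
$$\|\mathcal Sf\|^8\ll K^4(J\mathcal N+J^7),\tag{3.9}$$
where $\mathcal N$ is the number of quadruples $(j,j',l,l')$ with $|\xi_j-\xi_{j'}|\le C_0/J$.

### Step 5. Counting

Let $\mathcal D=[1,3]\times[0,2]$, and now regard $x_l,x_{l'}$ as continuous variables. The map $\xi$ is polynomial in $(x,x_l,x_{l'})$. Replacing each point by its grid square gives
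$$\mathcal N\ll J^8\operatorname{meas}\big\{(x,x',x_l,x_{l'})\in\mathcal D^4:\ |\xi(x)-\xi(x')|\ll1/J\big\}.$$
The Jacobian of $x=(a,\vartheta)\mapsto\xi(x)$ is
$$\mathcal J(x)=a\,(a_l-a_{l'})\big(a_l(\vartheta-\vartheta_l)^2-a_{l'}(\vartheta-\vartheta_{l'})^2\big).$$
By symmetry we may assume that $|\mathcal J(x')|\ge|\mathcal J(x)|$. By Bézout's theorem, each fibre of $\xi$ has at most six points with nonzero Jacobian. For fixed $x,x_l,x_{l'}$, the change of variables formula therefore bounds the measure of the admissible $x'$ by
$$\ll\min\big(1,\,J^{-2}|\mathcal J(x)|^{-1}\big)\le\big(J^2|\mathcal J(x)|\big)^{-1+\varepsilon/2}.$$

The function $|\mathcal J|^{-1+\varepsilon/2}$ is integrable over $\mathcal D^3$. Indeed, $\mathcal J/a$ is the product of the three quantities
$$a_l-a_{l'},\qquad\sqrt{a_l}\,(\vartheta-\vartheta_l)\pm\sqrt{a_{l'}}\,(\vartheta-\vartheta_{l'}),$$
and these can replace $(a_l,\vartheta_l,\vartheta_{l'})$ as coordinates, with Jacobian $\asymp1$.

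Hence $\mathcal N\ll J^{6+\varepsilon}$. With (3.9), this proves (3.3) and the proposition. ∎

**Corollary 6.** *In the setting of Proposition 5, let $M\ge1$ and let the points $y_m\in[1,\sqrt2]$ be $1/(3M)$-separated. Then, with $\ell^2$ norms on the right,*
$$\Big|\sum_{m,m'}b_mb'_{m'}\mathcal K(y_m,y_{m'})\Big|\ll(\lambda+M)^{1+\varepsilon}\lambda^{-1/2}K^{1/2}J^{7/8}\|b\|\|b'\|.$$

*Proof.* Let $\mathcal K_1=\psi(y)\psi(y')\mathcal K$, where $\psi\in C_c^\infty((\frac12,2))$ equals $1$ on $[1,\sqrt2]$. Its derivatives of order $r$ are $O_r(K\lambda^r)$.

Put $B=(\lambda+M)^{1+\varepsilon/2}$ and $g_B(y)=Bg(By)$, where $g$ is a Schwartz function with $\hat g=1$ near $0$. All moments of $g$ of positive order vanish. Taylor's formula therefore gives
$$\mathcal K_1=\mathcal K_1*(g_B\otimes g_B)+O_r\big(K(\lambda/B)^r\big),$$
and the error is admissible for large $r$.

The main term is the bilinear form with kernel $\mathcal K_1$, evaluated on $\sum b_mg_B(y_m-\cdot)$ and $\sum b'_mg_B(y_m-\cdot)$. Since $B\ge M$, these functions have $L^2$ norms $O(B^{1/2}\|b\|)$ and $O(B^{1/2}\|b'\|)$. Now apply Proposition 5. ∎

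## 4. Proof of Theorem 4

From now on $\varepsilon$ is small, $n$ is large, and $U\lessapprox U'$ means $U\ll n^{O(\varepsilon)}U'$. Put $X=n^{1/184}$, so that $Q=X^{55}$ and $M_0=X^{74}$. By complex conjugation and the substitution $d\mapsto-d \pmod c$, we may take the plus sign.

### Switching divisors

Let $G=\lceil Q/C\rceil$, so that $Q\le GC\lessapprox Q$. Split $[M,2M)$ into $G$ equal intervals. By Cauchy–Schwarz it suffices to show that
$$G\Sigma\lessapprox Q^2\|b\|^2$$
for $b$ supported in one of these intervals, where $\Sigma$ is the left side in Theorem 4.

Fix a smooth $w\ge0$ supported in $[\frac12,3]$, with $w\ge1$ on $[1,2]$. Summing over $d$ gives
$$\Sigma\le2C\sum_cw(c/C)\sum_{c\mid m-m'}b_m\bar b_{m'}\,e\Big(\frac{2\sqrt n(\sqrt m-\sqrt{m'})}c\Big).$$
The diagonal contributes $O(GC^2\|b\|^2)$ to $G\Sigma$, which is acceptable.

The remainder is twice the real part of the sum over $m>m'$. There we write $m-m'=cr$, so that $1\le r\le 2M/Q$. In particular we may assume $M\geq1$. The phase becomes $2r\sqrt n/(\sqrt m+\sqrt{m'})$.

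Restrict to a dyadic range $r\sim R$. The weight $w((m-m')/(rC))$ is the value of a fixed function in $C_c^\infty(\mathbb R^2)$ at $((m-m')/(RC),\,r/R)$. Fourier inversion thus separates $m,m',r$ in the weight, at bounded cost. It remains to bound
$$\mathcal T=\sum_{r\sim R}c_r\sum_{r\mid m-m'}b_mb'_{m'}\,e\Big(\frac{\lambda\, r/R}{y_m+y_{m'}}\Big),\qquad y_m=\sqrt{m/M},\quad\lambda=2R\sqrt{n/M},$$
for arbitrary $|c_r|\le1$ and $\|b\|=\|b'\|=1$. We need to show that
$$\mathcal T\lessapprox Q.\tag{4.1}$$
The $y_m$ are $1/(3M)$-separated, and
$$R\lessapprox X^{19},\qquad QR\lessapprox\lambda\lessapprox M_0.$$
Consequently
$$(\lambda+M)\lambda^{-1/2}R\lessapprox M_0Q^{-1/2}R^{1/2}=Q\,(R/X^{17})^{1/2}.\tag{4.2}$$
For any integer $H\ge1$ we can detect the congruence by
$$1_{r\mid m-m'}=\frac1{rH}\sum_{0\le s<rH}e\Big(\frac{Ms}r(y_m^2-y_{m'}^2)\Big).\tag{4.3}$$

### The range $R\le X^{17}$

Take $H=1$. For each pair $(r,s)$, absorb the exponential in (4.3) into $b,b'$, and apply Corollary 6 with $J=K=1$ and $\vartheta_1=0$. This gives $\mathcal T\lessapprox(\lambda+M)\lambda^{-1/2}R$, and (4.1) follows from (4.2).

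### The range $R>X^{17}$

Put
$$J=(R/X^{17})^4,\qquad\kappa=(J/\lambda)^{1/3},\qquad\Delta=\frac{\lambda\kappa}{2M},\qquad H=\lceil\Delta\rceil.$$
Since $J\lessapprox X^8$ and $\lambda\gtrapprox X^{72}$, we have $1\le J\le\min(R,\lambda^{1/7})$. Moreover,
$$J^5=R^{20}X^{-340}\lessapprox R^8X^{-112}=R^8Q^2M_0^{-3}\lessapprox R^6\lambda^2M^{-3}.$$
As $(R^2\Delta)^3=R^6\lambda^2J/(8M^3)$, this says that
$$J^2\lessapprox R^2\Delta.\tag{4.4}$$

For each pair $(r,s)$ in (4.3), write
$$a=\sqrt{r/R},\qquad s/r=\Delta(\nu+\vartheta),\qquad \nu\in\mathbb Z_{\ge0},\quad0\le\vartheta<1.$$
There are $O(H/\Delta)$ values of $\nu$, and $Ms/r=\frac12\lambda\kappa(\nu+\vartheta)$. For fixed $\nu$, the factor involving $\nu$ can be absorbed into $b,b'$. What remains is the phase of Proposition 5 at the point $(a,\vartheta)$.

By a *cell* we mean a value of $\nu$ together with a grid square. Let $K_{\nu,t}$ be the number of cells with index $\nu$ that contain at least $t$ pairs. The pairs with index $\nu$ split into families of sizes $K_{\nu,1},K_{\nu,2},\dots$, each with at most one pair in every square. Corollary 6 gives
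$$\mathcal T\lessapprox\frac{(\lambda+M)\lambda^{-1/2}J^{7/8}}{RH}\sum_{\nu,t}K_{\nu,t}^{1/2}.\tag{4.5}$$

Let $\mathcal P$ be the number of quadruples $(r,s,r',s')$ such that $(r,s)$ and $(r',s')$ lie in the same cell. Then $\sum_{\nu,t}tK_{\nu,t}\le\mathcal P$. Since $t\le n^{O(1)}$, Cauchy–Schwarz gives
$$\sum_{\nu,t}K_{\nu,t}^{1/2}\lessapprox(\mathcal PH/\Delta)^{1/2}.$$

A quadruple counted by $\mathcal P$ satisfies
$$|r-r'|\le3R/J,\qquad|sr'-s'r|\le4R^2\Delta/J.$$
Fix $r,r'$ and let $g=\gcd(r,r')$. The integer $sr'-s'r$ is a multiple of $g$. Its value determines $s$ modulo $r/g$, which leaves at most $gH$ choices of $(s,s')$. So there are $O(H(g+R^2\Delta/J))$ choices in all.

As $J\le R$, there are $O(R^2/J)$ admissible pairs $(r,r')$. Also $\sum_{r,r'\sim R}\gcd(r,r')\ll R^2\log 2R$. By (4.4),
$$\mathcal P\lessapprox H(R^2+R^4\Delta/J^2)\lessapprox HR^4\Delta/J^2.$$
Thus $\sum K_{\nu,t}^{1/2}\lessapprox HR^2/J$. Now (4.5) and (4.2) give
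$$\mathcal T\lessapprox(\lambda+M)\lambda^{-1/2}R\,J^{-1/8}\lessapprox Q.$$
This proves (4.1) and Theorem 4. ∎

## 5. Proof of Theorem 1

Keep $Q=n^{1/2-\delta}$ and $M_0=n^{2\delta}$. We call a quantity *negligible* if it is $O_B(n^{-B})$ with $B$ as large as we please. We shall prove that
$$|A(n)|\lessapprox n^{(k+\beta-1)/2}\big(QM_0^\theta+n^\theta\big).\tag{5.1}$$
Since $n^\theta=Q^{2\theta}M_0^\theta$, the first term dominates when $\theta\le\frac12$, and the second when $\theta\ge\frac12$. These are the two cases of Theorem 1.

### A smooth Farey dissection

For a lattice of covolume one in $\mathbb R^2$, Poisson summation gives $\sum_ve^{-\pi|v|^2/2}=2\sum_ve^{-2\pi|v|^2}$. Equivalently,
$$\sum_{v\ne0}\big(e^{-\pi|v|^2/2}-2e^{-2\pi|v|^2}\big)=1.$$
Apply this to the lattice of points $(c/Q,\,Q(cx-a))$ with $a,c\in\mathbb Z$, and group together the multiples of each primitive vector. Put
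$$W(u)=\sum_{g\in\mathbb Z\setminus0}\big(e^{-\pi g^2u/2}-2e^{-2\pi g^2u}\big),\qquad W_c(t)=W(c^2/Q^2+c^2Q^2t^2).$$
We obtain, for all real $x$,
$$1=W(Q^2)+\sum_{c\ge1}\sum_{(a,c)=1}W_c(x-a/c).$$
The function $W$ and its derivatives decay exponentially at infinity. It is also smooth at $0$, because Poisson summation gives
$$W(u)=1+\sqrt{2/u}\,\sum_{g\ne0}\big(e^{-2\pi g^2/u}-e^{-\pi g^2/(2u)}\big).$$

The function $\mathcal G(\tau)=e(-\tau(E+n))F(\tau)$ has period $1$ and mean value $A(n)$. By Theorem 3 it is at most $n^{O(1)}$ on the line $\operatorname{Im}\tau=1/n$. Hence, up to a negligible error,
$$A(n)=\sum_{c\le Qn^\varepsilon}\ \sum_{\substack{0\le a<c\\(a,c)=1}}\int_{\mathbb R}W_c(t)\,\mathcal G(a/c+z)\,dt,\qquad z=t+i/n.$$

Complete $(a,c)$ to a matrix $\gamma\in\Gamma$ with $0\le d<c$. Then $\|\gamma\|\ll c$ and
$$F\Big(\frac ac+z\Big)=\Big(\frac{-1}{cz}\Big)^k\rho(\gamma)\,F\Big(-\frac dc-\frac1{c^2z}\Big).$$
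For $m\in\mu+\mathbb Z_{\ge0}$ put $A_m=\Pi_\mu A(m-\mu)$, so that $F(\tau)=\sum_me(m\tau)e(\tau N)A_m$. Insert this expansion on the right. Up to a negligible error, $A(n)$ becomes a fixed finite linear combination, over $\mu$ and over $l\ge0$ with $N^l\ne0$, of the sums
$$\sum_{c\le Qn^\varepsilon}\ \sum_{\substack{0\le d<c\\(d,c)=1}}\ \sum_{m\in\mu+\mathbb Z_{\ge0}}I(m,c)\,R_{c,d}\,N^lA_m\,e(-md/c).\tag{5.2}$$
Here
$$R_{c,d}=e\big(-\tfrac ac(E+n)\big)\,\rho(\gamma)\,e\big(-\tfrac dcN\big),$$
$$I(m,c)=c^{-k-2l}\int_{\mathbb R}W_c(t)\,e(-zE)\,(-1/z)^{k+l}\,e\Big(-nz-\frac m{c^2z}\Big)dt.$$
We have $\|R_{c,d}\|\ll\|\rho(\gamma)\|$, so
$$\sum_{c\sim C}\sum_d\|R_{c,d}\|^2\lessapprox C^{2+2\beta}.\tag{5.3}$$
The matrix $e(-zE)$ and its derivatives grow at most polynomially in $t$. Since $cQ\ge1$, this growth is absorbed by the decay of $W_c$ in all the estimates below.

### The term $m=0$

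This term occurs only if $F$ is not cuspidal and $l\le D$. Substitute $t=u/n$. The integral becomes $n^{k+l-1}\int g(u)e(-u)du$, where $g^{(r)}(u)\ll_r(1+|u|)^{-k-l-r}$ because $cQ\le n$. Repeated integration by parts gives
$$\|I(0,c)\|\ll c^{-k-2l}n^{k+l-1}\le c^{-k-2D}n^{k+D-1}.$$
By (5.3) and Cauchy–Schwarz, the range $c\sim C$ contributes
$$\lessapprox C^{2+\beta-k-2D}n^{k+D-1}\le n^{(k+\beta-1)/2}\,C\,(n/C^2)^\theta.$$
This is largest at $C=1$ or at $C=Qn^\varepsilon$, and both values are within (5.1).

### The integrals with $m>0$

Here $m\gg1$. Put
$$t_0=\frac{\sqrt{m/n}}c,\qquad x=\frac{\sqrt{mn}}c\gg n^{1/5},\qquad t=t_0u,\qquad w=u+\frac ix .$$
Then $z=t_0w$ and $nz+m/(c^2z)=x(w+1/w)$. Therefore
$$I(m,c)=c^{-k-2l}t_0^{1-k-l}\int\mathcal A(u)\,e\big(-x(u+1/u)\big)du,$$
where
$$\mathcal A(u)=W\Big(\frac{c^2}{Q^2}+\frac{mu^2}{M_0}\Big)\,e(-t_0wE)\,(-1/w)^{k+l}\exp\Big(2\pi-\frac{2\pi}{uw}\Big).$$
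Since $\operatorname{Re}(1/(uw))=|w|^{-2}$, we have
$$\|\mathcal A(u)\|\ll_B(1+mu^2/M_0)^{-B}|w|^{-k-l}e^{-2\pi/|w|^2}.$$
Also $1+mu^2/M_0\ge m|w|^2/M_0$, because $c^2\le nM_0$. So the integral is $O_B((m/M_0)^{-B})$ for large $B$, and the terms with $m>M_0n^\varepsilon$ are negligible in total.

Let $m\le M_0n^\varepsilon$. The range $|u|\ll n^{-1/100}$ is negligible and may be removed by a smooth cutoff. On the remaining range, $\mathcal A$ and each of its derivatives under $u\partial_u$, $m\partial_m$ and $c\partial_c$ is $O(|u|^{-k-l}e^{-1/u^2})$.

Outside fixed neighbourhoods of $u=\pm1$, applying $u\partial_u$ to the phase gives a quantity of size $\gg x(|u|+|u|^{-1})$. Integration by parts on dyadic ranges shows that this part is negligible. At $u=\pm1$ we apply the stationary phase expansion to high order. Up to a negligible error,
$$I(m,c)=c^{-k-2l}t_0^{1-k-l}x^{-1/2}\sum_\pm e\big(\pm2\sqrt{mn}/c\big)\,\mathcal A_\pm(m,c).\tag{5.4}$$
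Each $\mathcal A_\pm$ is a fixed finite linear combination of terms $x^{-r}\partial_u^{r'}\mathcal A(\mp1)$ with $r,r'\ge0$. Hence it is bounded, as is each of its derivatives under $m\partial_m$ and $c\partial_c$.

By (2.1) and $mc^2\lessapprox n$, the scalar factor in (5.4) is
$$\frac{n^{(k-1)/2}}{c\,m^{k/2}}\Big(\frac n{mc^2}\Big)^{(l-1/2)/2}\lessapprox\frac{n^{(k+\beta-1)/2}}{c^{1+\beta}\,m^{(k+\beta)/2}}.\tag{5.5}$$
Thus the logarithmic terms cause no loss.

### Conclusion

Insert (5.4) in (5.2), and restrict to dyadic ranges $c\sim C$, $m\sim M$. Fourier inversion in $(\log m,\log c)$ separates the variables in $\mathcal A_\pm$ at bounded cost. By (5.5), the contribution of these ranges is
$$\lessapprox\frac{n^{(k+\beta-1)/2}}{C^{1+\beta}M^{(k+\beta)/2}}\ \sup_{b,\pm}\ \sum_{c\sim C}\sum_d\|R_{c,d}\|\,\Big|\sum_{m\sim M}b_m\,e\Big(\frac{-md\pm2\sqrt{mn}}c\Big)\Big|,$$
where the supremum is over vectors $b_m\in V$ with $|b_m|\le|A_m|$.

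Apply Cauchy–Schwarz and (5.3), then Theorem 4 in each coordinate, and finally Theorem 3. The sum over $c,d$ is
$$\lessapprox C^{1+\beta}\cdot Q\cdot M^{(k+\beta)/2+\theta}.$$
Each of the $O(\log^2n)$ dyadic ranges therefore contributes $\lessapprox n^{(k+\beta-1)/2}QM_0^\theta$. This proves (5.1), and with it Theorem 1. ∎

## References

[BBF] J. Bajpai, S. Bhakta, R. Finder, *Growth of Fourier coefficients of vector-valued automorphic forms*, arXiv:2012.15659.

[BI] E. Bombieri, H. Iwaniec, *On the order of $\zeta(\frac12+it)$*, Ann. Scuola Norm. Sup. Pisa 13 (1986), 449–472.

[DFI] W. Duke, J. Friedlander, H. Iwaniec, *Bounds for automorphic $L$-functions*, Invent. Math. 112 (1993), 1–8.

[DLY] A. Dasgupta, W. H. Leung, M. P. Young, *The second moment of the $GL_3$ standard $L$-function on the critical line*, arXiv:2407.06962.

[GHG] C. de Gois, K. Hansenne, O. Gühne, *Uncertainty relations from graph theory*, arXiv:2207.02197.

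[HO] M. B. Hastings, R. O'Donnell, *Optimizing strongly interacting fermionic Hamiltonians*, STOC 2022.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

[Hu] B. Huang, *On the Rankin–Selberg problem*, arXiv:2002.00591.

[KM1] M. Knopp, G. Mason, *On vector-valued modular forms and their Fourier coefficients*, Acta Arith. 110 (2003), 117–124.

[KM2] M. Knopp, G. Mason, *Vector-valued modular forms and Poincaré series*, Illinois J. Math. 48 (2004), 1345–1366.

[KM3] M. Knopp, G. Mason, *Logarithmic vector-valued modular forms and polynomial-growth estimates of their Fourier coefficients*, arXiv:1109.5740.

[LL] W.-C. W. Li, L. Long, *Fourier coefficients of noncongruence cuspforms*, arXiv:1012.3062.

[Rac] J. Rached, *Noncongruence cusp forms, Veech groups and enumeration*, arXiv:2609.28514.

[Ran] R. A. Rankin, *Contributions to the theory of Ramanujan's function $\tau(n)$ and similar arithmetical functions II*, Proc. Cambridge Philos. Soc. 35 (1939), 357–372.

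[S] A. Selberg, *On the estimation of Fourier coefficients of modular forms*, Proc. Sympos. Pure Math. 8 (1965), 1–15.
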